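\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\ee{\mathrm{e}}
\newcommand\eps{\varepsilon}
\newcommand\T{\mathcal{T}}
\newcommand\CC{\mathcal{C}}
\newcommand\LL{\mathcal{L}}
\newcommand\one{\mathbf{1}}
\DeclareMathOperator{\ind}{ind}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\title[Local limit theorems beyond spectral positive-recurrence]{Local limit theorems in relatively hyperbolic groups beyond spectral positive-recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take a finitely supported, symmetric, aperiodic random walk on a non-elementary relatively hyperbolic group, with return probabilities $p_n$ and inverse spectral radius $R$.
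Dussaule proved that $p_n\asymp R^{-n}n^{-3/2}$ if the walk is spectrally positive-recurrent.
We remove this hypothesis.
For every such walk and arbitrary parabolic subgroups, we express $R^np_n$, up to bounded factors in value and in time, through the return probabilities of the walks induced on the parabolic subgroups.
For convergent walks the result is precise: $R^np_n$ equals an explicit sum of parabolic heat kernels at a time $t_n\sim n$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random walks and local limit theorems}
Let $\mu$ be a probability measure on a finitely generated group $\Gamma$.
The associated random walk has transition probabilities $p_n(x,y)=\mu^{*n}(x^{-1}y)$ and Green function $G(x,y|r)=\sum_n p_n(x,y)r^n$, whose radius of convergence we call $R$.
A local limit theorem describes $R^np_n(e,e)$ for large $n$.
We write $f\lesssim g$ when $f/g$ is bounded above, and $f\asymp g$ when $g/f$ is too.

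\emph{Throughout, $\Gamma$ is a non-elementary relatively hyperbolic group, and $\mu$ is finitely supported, symmetric, admissible (its support generates $\Gamma$) and aperiodic ($p_n(e,e)>0$ for large $n$).}
Let $\Omega_0$ be a set of representatives of the conjugacy classes of maximal parabolic subgroups.
It is finite, and we assume that it is non-empty, since for hyperbolic groups S.~Gou\"ezel \cite{Gouezel} proved that $R^np_n(e,e)\sim Cn^{-3/2}$.

Give a path $(x_0,\dots,x_n)$ the weight $\prod_i R\mu(x_{i-1}^{-1}x_i)$.
For $H\in\Omega_0$ and $h,h'\in H$, let $Q_H(h,h')$ be the total weight of the paths of positive length from $h$ to $h'$ with no intermediate vertex in $H$.
This \emph{first return kernel} has norm at most $1$ on $\ell^2(H)$, and $\mu$ is \emph{spectrally degenerate along $H$} if the norm is $1$.
Set
$$u_m=\sum_{H\in\Omega_0}Q_H^m(e,e),\qquad a=\frac{1}{G'(e,e|R)}\in[0,\infty).$$
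The series $\sum mu_m$ always converges.
In the terminology of M.~Dussaule \cite{D1}, $\mu$ is \emph{divergent} if $a=0$ and \emph{convergent} otherwise.
It is \emph{spectrally positive-recurrent} if it is divergent and $\sum m^2u_m<\infty$.

The main theorem of \cite{D1} states that $R^np_n(e,e)\asymp n^{-3/2}$ for spectrally positive-recurrent walks.
This was sharpened to an equivalent in \cite{D2} when there is no spectral degeneracy.
Other behaviours were first found on free products by D.~Cartwright \cite{Cartwright}; see also \cite{Woess,CG}.
For convergent walks and virtually abelian parabolic subgroups, Dussaule, M.~Peign\'e and S.~Tapie \cite{DPT1} proved that $R^np_n(e,e)\sim Cn^{-d/2}$, where $d$ is the least rank of a degenerate parabolic subgroup.
Their argument extends to other parabolic subgroups under two hypotheses on Martin boundaries.
In \cite{DPT2} they built divergent walks on $\mathbb Z^3*\mathbb Z^5$ and $\mathbb Z^3*\mathbb Z^6$ with decay $n^{-5/3}$ and $n^{-3/2}(\log n)^{-1/2}$.
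We also recall an announcement by Dussaule of a classification, up to bounded factors, for virtually nilpotent parabolic subgroups.
We have not been able to consult it, and we claim no novelty for that case.

\medskip
Our aim is to treat all walks and all parabolic subgroups at once.
In this generality $u_m$ need not be polynomial, nor regular in any sense.
We therefore use the equivalence relation that is customary for return probabilities.

\begin{definition}
We say that $f$ is \emph{dominated} by $g$ if there is $C$ such that $f(m)\le Cg(n)$ whenever $n\ge C$ and $m\ge Cn$.
We write $f\simeq g$ if each function is dominated by the other.
\end{definition}

If $g$ is non-increasing and $g(2n)\asymp g(n)$, then $f\simeq g$ is the same as $f\asymp g$ for large $n$.

\begin{definition}
For $s>0$, set
$$\psi(s)=as+\sum_{m\ge1}(\ee^{-ms}-1+ms)\,u_m,\qquad \eta(s)=\frac{s^2\psi''(s)}{\psi(s)}.$$
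For $t>0$, let $s_t$ be the solution of $\psi(s_t)=1/t$.
\end{definition}

\begin{theorem}\label{main}
With no further assumption on $\mu$ or on the parabolic subgroups,
$$R^np_n(e,e)\simeq u_{\lceil 1/s_n\rceil}+\frac{s_n}{n}\exp\Big(-\frac1{\eta(s_n)}\Big).$$
\end{theorem}

For convergent walks we can remove the unspecified constants.
For $x\in\Gamma$ and $h\in H$, let $F_{H,0}(x,h)$ be the total weight of the paths from $x$ to $h$ whose only vertex in $H$ is the last one. Put
$$\Delta_H=1-Q_H,\qquad V_H(h,h')=\sum_{x\in\Gamma}F_{H,0}(x,h)F_{H,0}(x,h').$$

\begin{theorem}\label{mainconv}
Assume that $\mu$ is convergent. Then each $V_H$ is bounded and invertible on $\ell^2(H)$, and there is a sequence $t_n\sim n$ such that, for large $n$,
$$R^np_n(e,e)=U(t_n),\qquad\text{where}\quad U(t)=\sum_{H\in\Omega_0}\exp\big(-tV_H^{-1}\Delta_H\big)(e,e).$$
Moreover $R^np_n(e,e)\simeq u_n$. If $u_{2n}\asymp u_n$, then $R^np_n(e,e)\sim U(n)\asymp u_n$.
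\end{theorem}

Here are two applications. The first item of the next corollary is the theorem of \cite{D1}.

\begin{corollary}\label{corpower}
Assume that $\mu$ is divergent.
\begin{enumerate}
\item If $\sum m^2u_m<\infty$, then $R^np_n(e,e)\asymp n^{-3/2}$.
\item If $u_m\asymp m^{-3}$, then $R^np_n(e,e)\asymp n^{-3/2}(\log n)^{-1/2}$.
\item If $u_m\asymp m^{-\alpha}$ with $2<\alpha<3$, then $R^np_n(e,e)\asymp n^{-\alpha/(\alpha-1)}$.
\end{enumerate}
\end{corollary}

Let $\phi_H(n)$ be the return probability at time $n$ of a lazy simple random walk on $H$, and let $\mathcal D$ be the set of $H\in\Omega_0$ along which $\mu$ is spectrally degenerate.

\begin{corollary}\label{coramenable}
Assume that the groups in $\mathcal D$ are amenable.
\begin{enumerate}
\item If $\mu$ is convergent, then $R^np_n(e,e)\simeq\sum_{H\in\mathcal D}\phi_H(n)$.
\item If $\mu$ is divergent, let $d$ be the least degree of a group of polynomial growth in $\mathcal D$, with $d=\infty$ if there is none. Then $d\geq5$, and $R^np_n(e,e)$ is $\asymp n^{-5/3}$ if $d=5$, $\asymp n^{-3/2}(\log n)^{-1/2}$ if $d=6$, and $\asymp n^{-3/2}$ if $d\ge7$.
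\end{enumerate}
\end{corollary}

For instance, if $\mu$ is convergent and the groups in $\mathcal D$ are polycyclic of exponential growth, then $R^np_n(e,e)\simeq\exp(-n^{1/3})$, by \cite{Alexopoulos}.
For divergent walks we only determine the order of magnitude, and we do not obtain an analogue of Theorem~\ref{mainconv}.

\medskip
Both theorems come from estimates on spectral measures.
Let $P$ be the Markov operator of $\mu$ on $\ell^2(\Gamma)$ and let $\Delta=1-RP$. Define
$$N(\lambda)=\one_{[0,\lambda)}(\Delta)(e,e),\qquad \nu(\lambda)=\sum_{H\in\Omega_0}\one_{[0,\lambda)}(\Delta_H)(e,e).$$
In the convergent case, define $\tilde\nu$ like $\nu$, with $V_H^{-1/2}\Delta_HV_H^{-1/2}$ in place of $\Delta_H$.

\begin{theorem}\label{mainspec}
There are $C,\eta_0>0$ such that the following holds for small $s>0$.
\begin{enumerate}
\item If $\eta(s)\le\eta_0$, then $N(\psi(s)/C)\le\nu(s)\le N(C\psi(s))$.
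\item In all cases, $N(\psi(s))\le Cs\psi(s)$ and $N\big(C\psi(s)/\eta(s)\big)\ge \eta(s)s\psi(s)/C$.
\end{enumerate}
If $\mu$ is convergent and $0<\delta<1$, then $\tilde\nu((1-\delta)\lambda)\le N(\lambda)\le\tilde\nu((1+\delta)\lambda)$ for small $\lambda$.
\end{theorem}

\subsection{Organization of the paper}
Sections~\ref{secgeo} and~\ref{secprelim} collect the geometric and analytic tools.
We rely on the relative Ancona inequalities of Dussaule and I.~Gekhtman \cite{DG} and on two estimates from \cite{D1}, all stated in Theorem~\ref{known}.

In Section~\ref{secparabolic}, we show that moving $r$ away from $R$ shifts the spectrum of the first return kernels by roughly $G(e,e|R)-G(e,e|r)$.
This is a coarse form of the functional equations for free products \cite[Section~9]{Woess}.
It lets us integrate the differential inequality of \cite{D1}, and the function $\psi$ appears.

Estimates on a few derivatives of the Green function cannot detect corrections such as $\exp(-n^{1/3})$.
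The main step, in Section~\ref{secdecoupling}, is therefore an approximation in operator norm.
When $\eta$ is small, the resolvent of $P$ is close to a sum of almost orthogonal terms, one for each parabolic coset.
The norm bounds come from splitting geodesics with respect to a base point, as in Haagerup's inequality \cite{Haagerup} and its relative version \cite{DS}.
We combine this with the classical duality proof of Hardy's inequality.

Section~\ref{secLLT} derives the results stated above.

\section{Relatively hyperbolic groups}\label{secgeo}
Fix a finite symmetric generating set $S$, with word distance $d$, and write $|x|=d(e,x)$.
Let $\hat d$ be the distance in the Cayley graph $\hat\Gamma$ for the generating set $S\cup\bigcup_{H\in\Omega_0}H$.
This graph is hyperbolic. Its geodesics, viewed as sequences of vertices, are called \emph{relative geodesics}.
The word \emph{coset} always means a left coset of some $H\in\Omega_0$.
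A relative geodesic has at most two vertices in a given coset, and they are consecutive.

For a coset $Y$, let $\pi_Y(x)$ be a $d$-nearest point to $x$ in $Y$.
We choose it equivariantly, by setting $\pi_Y(x)=x\pi_{x^{-1}Y}(e)$.
Write $d_Y(x,y)=d(\pi_Y(x),\pi_Y(y))$.
In the next lemma, proximity refers to $d$.
The first two items are \cite[Theorem~3.26 and Proposition~3.15]{Osin}, and the others are proved in \cite[Sections~1.1 and~2]{Sisto}.

\begin{lemma}\label{geo}
There is $D\ge1$ with the following properties.
\begin{enumerate}
\item In a relative geodesic triangle, each vertex of a side is within $D$ of a vertex of one of the other sides.
\item If the endpoints of two relative geodesics are respectively within $\rho$ of each other, then each vertex of one is within $\rho'$ of a vertex of the other, where $\rho'$ only depends on $\rho$.
\item If a relative geodesic starting at $x$ meets a coset $Y$, its first vertex in $Y$ is within $D$ of $\pi_Y(x)$.
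\item If $d_Y(x,y)\ge D$, every relative geodesic from $x$ to $y$ has an edge with both ends in $Y$.
\item We have $d_Y(x,y)\le d(x,y)+D$, and $\pi_Y(Y')$ has diameter at most $D$ for distinct cosets $Y,Y'$.
\end{enumerate}
\end{lemma}

Given $H\in\Omega_0$, put $\T=\pi_H^{-1}(e)$.
Each $x\in\Gamma$ is uniquely a product $hv$ with $h\in H$ and $v\in\T$, and then $h=\pi_H(x)$.
Call $y,y'$ \emph{neighbours} if $\mu(y^{-1}y')>0$.

\begin{lemma}\label{cutoff}
There are $\theta<1$, $D_1$ and $\chi:\Gamma\to[0,1]$ such that $\chi=1$ on $\T$ and $\chi(y)=0$ if $|\pi_H(y)|>D_1$, with the following property.
If $y,y'$ are neighbours and $\chi(y)\ne\chi(y')$, then
$$D\le|\pi_H(y)|\le D_1\qquad\text{and}\qquad|\chi(y)-\chi(y')|\lesssim\theta^{\hat d(e,y)}.$$
\end{lemma}

\begin{proof}
Let $(x|y)$ be the Gromov product of $\hat\Gamma$ based at $e$.
For $\theta$ close to $1$, the chain construction of visual metrics \cite[Chapter~7]{GH} gives a metric $\varrho$ on $\Gamma$ with $\varrho(x,y)\asymp\theta^{(x|y)}$ for $x\neq y$.
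If $d_H(x,y)\ge D$, then $(x|y)\le1$ by Lemma~\ref{geo}(4), so $\varrho(x,y)\ge c$ for some fixed $c>0$.

Let $D_0$ bound $d_H$ on pairs of neighbours, and put $\mathcal Z=\{x:|\pi_H(x)|\le D+D_0\}$.
The function $\chi=\max(0,1-\varrho(\cdot,\mathcal Z)/c)$ equals $1$ on $\mathcal Z$ and vanishes where $|\pi_H|\ge 2D+D_0$.
So we can take $D_1=2D+2D_0$.
The last estimate holds because $\chi$ is $\varrho$-Lipschitz and $\hat d(e,y)-(y|y')$ is bounded for neighbours.
\end{proof}

\section{Preliminary results on the Green function}\label{secprelim}

\subsection{Kernels and traces}
We identify operators on $\ell^2(\Gamma)$ with their kernels, so that products and powers of kernels are compositions.
The symbol $\le$ is the entrywise order, and $\preceq$ is the order of quadratic forms.
We constantly use that $|K|\le K'$ implies $\|K\|\le\|K'\|$.
For a symmetric kernel $K\ge0$, the norm is the maximum of the spectrum.

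If $K$ is $\Gamma$-invariant, we write $K(x)=K(e,x)$, $\tau(K)=K(e)$ and $\|K\|_2^2=\sum_xK(x)^2$.
The functional $\tau$ is a trace on bounded invariant operators.
An invariant kernel on $H$ extends to an invariant kernel on $\Gamma$ which vanishes between different cosets of $H$, and which has the same norm and trace.
We do not distinguish between the two.
The restriction of $K$ to $H\times H$ is denoted by $K_H$.

For a bounded self-adjoint invariant operator $T$, let $\ind(T)=\tau(\one_{(-\infty,0)}(T))$.
The following facts are standard consequences of the min-max principle and the polar decomposition; see \cite[Section~2.1]{Luck}.
They also hold for matrices of invariant operators, with the unnormalized trace.

\begin{lemma}\label{index}
If $T\preceq T'$, then $\ind(T')\le\ind(T)$.
If $Z$ is invariant and invertible, then $\ind(Z^*TZ)=\ind(T)$.
For every bounded invariant $Z$ and every $t>0$, we have $\ind(t-ZZ^*)=\ind(t-Z^*Z)$.
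\end{lemma}

In particular $\tau(f(T'))\le\tau(f(T))$ if $T\preceq T'$ and $f$ is non-increasing.

\begin{lemma}\label{discrete}
Let $T\ge0$ be a symmetric invariant kernel with $\|T\|\le1$ and $\tau(T^l)>0$ for some odd $l$.
Then $T^l\succeq2\tau(T^l)-1$, and there is $C$ such that, for large $n$,
$$C^{-1}\tau(\ee^{-Cn(1-T)})\le\tau(T^n)\le\tau(\ee^{-n(1-T)/C}).$$
\end{lemma}

\begin{proof}
The kernel $T^l-\tau(T^l)$ is non-negative, so its norm is at most $1-\tau(T^l)$. This gives the first claim.
Hence $|x|\le\ee^{-(1-x)/C}$ on the spectrum of $T$ for some $C$, which gives the upper bound.

Let $n$ be even. On $[1/2,1]$ we have $\ee^{-2n(1-x)}\le x^n$.
For $x<1/2$ and $C$ large, we have $\ee^{-Cn(1-x)}\le\tau(T^2)^{n/2}\le\tau(T^n)$.
Thus $\tau(\ee^{-Cn(1-T)})\le2\tau(T^n)$.
For odd $n$, use $\tau(T^n)\ge\tau(T^l)\tau(T^{n-l})$.
\end{proof}

\subsection{Known estimates}
Since $\Gamma$ is non-amenable, $\|P\|=1/R<1$ and $G(e,e|R)<\infty$; see \cite{Woess}.
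Let $\eps_0=\min(1,R-1)$. For $0\le\eps\le\eps_0$, set
$$r=\frac{R}{1+\eps},\qquad g_\eps=\frac{1}{1+\eps}G(\cdot,\cdot|r).$$
For $\eps>0$ we have $g_\eps=(\Delta+\eps)^{-1}$, which has norm $1/\eps$.
\emph{When the index $\eps$ is omitted, it is understood to be positive. Implicit constants never depend on it.}
Define
$$B=\tau(g^2),\qquad J=\sum_{H\in\Omega_0}\tau\big((g_H)^3\big),\qquad s=s(\eps)=g_0(e)-g(e).$$
The functions $B$ and $J$ are non-increasing in $\eps$ and bounded below, and $ds/d\eps=B$.

By admissibility, $g(x,y)$ changes by a bounded factor when $x$ or $y$ moves by a bounded $d$-distance.
We call this the Harnack inequality.
We also always have $g(x,z)g(z,y)\le g(e)g(x,y)$.

\begin{theorem}\label{known}
The following estimates hold.
\begin{enumerate}
\item \textup{(Ancona inequalities \cite{DG}, in the form of \cite[Section~1.2]{D1}.)} If $z$ is at bounded $d$-distance from a vertex of a relative geodesic from $x$ to $y$, then $g(x,y)\asymp g(x,z)g(z,y)$.
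\item \textup{(\cite[Lemma~5.4]{D1}.)} The sums $\sum_{\hat d(e,x)=m}g_0(x)^2$ are bounded uniformly in $m$.
\item \textup{(\cite[Proposition~5.6]{D1}.)} $\tau(g^3)\asymp B^3(1+J)\asymp B^3J$.
\end{enumerate}
\end{theorem}

Together with Lemma~\ref{geo}, the first item gives
\begin{equation}\label{ancona}
g(x,y)\asymp g(x,\pi_Yx)\,g(\pi_Yx,\pi_Yy)\,g(\pi_Yy,y)\qquad\text{if $y\in Y$ or $d_Y(x,y)\ge D$.}
\end{equation}

\subsection{First return and first entrance kernels}
Let $q_H$ and $F_H$ be defined like $Q_H$ and $F_{H,0}$, with $r\mu$ in place of $R\mu$.
We extend $F_H$ to an invariant kernel on $\Gamma$, so that $F_H(x,y)$ counts the paths from $x$ that first enter $yH$ at $y$.
Note that $F_H\le g/g(e)$.
We drop the index $H$ when no confusion is possible.

We have $\sum_mq^m=(1+\eps)g_H$, also for $\eps=0$.
So $g_H(\cdot,e)$ is a positive $q$-superharmonic function, and the Schur test gives $\|q\|\le1$ and $\|Q_H\|\le1$.
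The walk can step out of $H$ and back, so $q(e,e)$ is bounded below.
By Lemma~\ref{discrete}, the spectrum of $q$ is bounded away from $-1$.
Therefore
\begin{equation}\label{smoothing}
A:=(1+\eps)(1-q)=g_H^{-1}\qquad\text{satisfies}\qquad\|Aq^M\|\lesssim1/M\quad(M\ge1).
\end{equation}

Splitting paths at their first visit to a coset gives $g=Fg_H$, that is $F=gA$.
Differentiating $A=g_H^{-1}$, we get
\begin{equation}\label{defW}
\frac{dA}{d\eps}=A(g^2)_HA=(F^*F)_H=:W.
\end{equation}
For $\xi\in\ell^2(H)$, the function $F\xi$ agrees with $\xi$ on $H$, so $W\succeq1$.
Moreover $(\Delta+\eps)F\xi=A\xi$ is supported in $H$. Hence
\begin{equation}\label{variational}
\langle A\xi,\xi\rangle=\min\{\langle(\Delta+\eps)f,f\rangle:f\in\ell^2(\Gamma),\ f|_H=\xi\},
\end{equation}
and the minimum is attained at $F\xi$.
Using $F\xi$ as a test function at $\eps'>\eps$ gives
\begin{equation}\label{concave}
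A_{\eps'}\preceq A+(\eps'-\eps)W.
\end{equation}

\subsection{The function $\psi$}
By Theorem~\ref{known}(2), the sum $\sum_m(m+1)u_m=\sum_H\|(g_0)_H\|_2^2$ is finite, so $\psi$ is well defined.
Its derivative is non-negative, increasing and concave.
Therefore $\psi(\sigma)\le\sigma\psi'(\sigma)\le2\psi(\sigma)$ and $\sigma\psi''(\sigma)\le\psi'(\sigma)$ for all $\sigma>0$.
Also $\eta(\sigma)/\sigma=\psi''(\sigma)\cdot\sigma/\psi(\sigma)$ is non-increasing.
For real $j\ge1$, we deduce that
\begin{equation}\label{psi}
j\psi(\sigma)\le\psi(j\sigma)\le j^2\psi(\sigma),\qquad\eta(j\sigma)\le j\eta(\sigma),\qquad\eta(\sigma)\le2.
\end{equation}
For bounded $\sigma$, we have $\eta(\sigma)\gtrsim\sigma$ and
\begin{equation}\label{psisecond}
\psi''(\sigma)\asymp\sum_{m\ge0}\binom{m+2}{2}\ee^{-m\sigma}u_m=\int\frac{d\nu(\lambda)}{(1-\ee^{-\sigma}(1-\lambda))^3}\asymp\int\frac{d\nu(\lambda)}{(\lambda+\sigma)^3}.
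\end{equation}
So $\psi''$ and $\eta$ change by bounded factors when $\sigma$ does.
It also follows that $\nu(\sigma)\lesssim\sigma^3\psi''(\sigma)\lesssim\sigma\psi(\sigma)$ for $\sigma\le1$.
As $\nu$ is bounded, $\nu(\sigma)\lesssim\sigma\psi(\sigma)$ for all $\sigma$.

\section{Green functions of the parabolic subgroups}\label{secparabolic}

\subsection{Bounding the first entrance kernel}
Fix $H\in\Omega_0$. For $v\in\T$, consider the invariant kernel $F_v(h,h')=F(hv,h')$ on $H$.
Then $W=\sum_{v\in\T}F_v^*F_v$.

Each fixed $F_v$ is controlled by $q$.
Indeed $F_e=1$. For $v\ne e$, fix a path of positive weight from some $h_v\in H$ to $v$ that does not return to $H$.
Prefixing it to the paths counted by $F_v$ gives
\begin{equation}\label{prefix}
F_v(h,h')\le C_v\,q(hh_v,h'),\qquad (F_{v,0}-F_v)(h,h')\le C_v\,(Q_H-q)(hh_v,h'),
\end{equation}
where $F_{v,0}$ is the value at $\eps=0$ and $C_v$ does not depend on $\eps$.
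In particular $\|F_v\|\le C_v$.

\begin{proposition}\label{entrance}
Uniformly in $v\in\T$, we have $\|F_v\|\lesssim g(v)$. Hence $\|W\|\lesssim B$.
\end{proposition}

\begin{proof}
By~\eqref{ancona}, $F_v\lesssim g(v)g_H$, so $k=\sup_v\|F_v\|/g(v)$ is finite for each $\eps>0$.
We bound it uniformly.

Fix $h\in H$, let $f=F(\cdot,h)$, and let $\chi$ be given by Lemma~\ref{cutoff}.
Since $(\Delta+\eps)f=A(\cdot,h)\le2\delta_h$, we have
$$(\Delta+\eps)(\chi f)(y)\le2\chi(h)\delta_h(y)+R\sum_{y'}\mu(y^{-1}y')\,|\chi(y)-\chi(y')|\,f(y').$$
Apply $g$ and evaluate at $v\in\T$. The left side becomes $f(v)$.
In a non-zero term of the sum, $y'=h'v'$ with $|h'|\le D_1$ and $v'\in\T$, and $d_H(v,y)\ge D$.
So $g(v,y)\lesssim g(v)g(v')$, by~\eqref{ancona} and the Harnack inequality. We obtain
$$\frac{F_v(e,h)}{g(v)}\lesssim\one_{|h|\le D_1}+\sum_{|h'|\le D_1}\sum_{v'\in\T}\theta^{\hat d(e,v')}g(v')F_{v'}(h',h).$$
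Taking operator norms, there is a uniform $C$ such that
$$k\le C+C\sum_{v'\in\T}\theta^{\hat d(e,v')}g(v')\|F_{v'}\|.$$

By Theorem~\ref{known}(2), the series $\sum\theta^{\hat d(e,v')}g_0(v')^2$ converges.
Choose a finite set outside which its sum is at most $1/(2C)$.
Bound $\|F_{v'}\|$ by $C_{v'}$ on this set and by $kg(v')$ elsewhere.
This gives $k\le C'+k/2$ with $C'$ independent of $\eps$.
\end{proof}

\subsection{Relations between $\eps$, $s$ and $\psi$}

\begin{proposition}\label{shift}
There are $c_1,C_1>0$ such that
$$c_1s\preceq A\qquad\text{and}\qquad\Delta_H\preceq A\preceq\Delta_H+C_1s.$$
\end{proposition}

\begin{proof}
As $\eps\to0$, the kernel $A$ tends to $\Delta_H$ entrywise.
By~\eqref{defW} and Proposition~\ref{entrance}, $A-\Delta_H=\int_0^\eps W$ is positive and has norm $\lesssim\int_0^\eps B=s$.
This proves the second statement.

For the first one, \eqref{ancona} gives $B\lesssim\|g_H\|_2^2\sum_{v\in\T}g(v)^2\lesssim\sum_{v\in\T}g(v)^2$.
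Hence, for $h,h'\in H$,
$$g^2(h,h')\gtrsim\sum_{p\in H}\sum_{v\in\T}g(h,p)g(v)^2g(p,h')\gtrsim B\,(g_H)^2(h,h').$$
Integrate this from $\eps'$ to $\eps$, using that the entries of $g$ decrease with $\eps$. For some $c_1>0$ and all $\eps'<\eps$,
$$(g_{\eps'})_H\ge g_H+c_1\big(s(\eps)-s(\eps')\big)(g_H)^2.$$
Since $g_H\succeq0$, the right side has norm $\|g_H\|+c_1(s(\eps)-s(\eps'))\|g_H\|^2$.
So the locally Lipschitz function $\eps\mapsto1/\|g_H\|$ has derivative at least $c_1B$ almost everywhere.
Thus $1/\|g_H\|\ge c_1s$.
\end{proof}

\begin{proposition}\label{scales}
We have
$$\eps\asymp\psi(s),\qquad \eps B\asymp s,\qquad sBJ\asymp\eta(s).$$
\end{proposition}

\begin{proof}
By Proposition~\ref{shift}, $A$ lies between two constant multiples of $\Delta_H+s$ as a quadratic form.
Lemma~\ref{index} and~\eqref{psisecond} then give $J\asymp\psi''(s)$.
Take $s$ as the variable. By Theorem~\ref{known}(3),
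$$\frac{d\eps}{ds}=\frac1B,\qquad\frac{d}{ds}\Big(\frac1B\Big)=\frac{2\tau(g^3)}{B^3}\asymp\psi''(s).$$
As $\eps\to0$, $B$ tends to $G(e,e|R)+RG'(e,e|R)$. So the initial value of $1/B$ is comparable to $a=\psi'(0)$, both being zero in the divergent case.
Integrating twice gives $1/B\asymp\psi'(s)$ and $\eps\asymp\psi(s)$.
The other two estimates follow from $s\psi'(s)\asymp\psi(s)$.
\end{proof}

\section{Decoupling the parabolic cosets}\label{secdecoupling}
In this section, $\eta$ stands for $\eta(s(\eps))$. Our goal is the following comparison.

\begin{theorem}\label{decoupling}
There is $C$ such that, with $\omega=C\eta^{1/7}/\eps$, the functions
$$n(t)=\ind(t-g)\qquad\text{and}\qquad n_{\rm par}(t)=\sum_{H\in\Omega_0}\ind\big(t-W_H^{1/2}g_HW_H^{1/2}\big)$$
satisfy $n(t+\omega)\le n_{\rm par}(t)$ and $n_{\rm par}(t+\omega)\le n(t)$ for all $t>0$.
\end{theorem}

Here $W_H$ is the operator~\eqref{defW} associated with $H$.

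\subsection{A Hardy inequality}
For each $x\ne e$, choose a vertex of $\hat\Gamma$ adjacent to $x$ and closer to $e$.
This defines a tree rooted at $e$, and the branch $[e,x]$ is a relative geodesic.
Write $p\unlhd x$ if $p\in[e,x]$.
We introduce the kernels
$$\CC(p,x)=g(p,x)\one_{p\unlhd x},\qquad E_\rho(x,y)=\one_{d(x,y)\le\rho},\qquad\LL_f(z,y)=f(z,y)\one_{z=\pi_{yH}(e)},$$
where $f$ is an invariant kernel on $H$.
The kernel $\CC$ is not invariant, but it is bounded since $\CC\le g$.
The operator $\LL_f$ is block diagonal, with one non-zero row in each coset of $H$. So $\|\LL_f\|=\|f\|_2$.

\begin{lemma}\label{hardy}
Fix $\rho\ge0$. For every bounded symmetric invariant kernel $\gamma\ge0$ on $H$,
$$\|\gamma E_\rho\CC\|^2\lesssim B\|\gamma\|^2+B^2\|g_H\gamma\|_2^2,$$
where the implicit constant only depends on $\rho$.
\end{lemma}

\begin{proof}
If $p\unlhd p'\unlhd x$, then $g(p,x)\lesssim g(p,p')g(p',x)$.
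Summing over $x$ gives $\CC\CC^*\lesssim B(\CC+\CC^*)$.
So $\mathcal N=\|\gamma E_\rho\CC\|$ satisfies $\mathcal N^2\lesssim B\|\gamma E_\rho\CC E_\rho\gamma\|$.

We claim that, for some $\rho'$,
\begin{equation}\label{hardyclaim}
\CC E_\rho\lesssim E_{\rho'}+\CC E_{\rho'}\LL_{g_H}.
\end{equation}
The entry $(p,y)$ on the left is a sum of boundedly many terms $g(p,x)$ with $p\unlhd x$ and $d(x,y)\le\rho$.
Let $z=\pi_{yH}(e)$. By Lemma~\ref{geo}(2,3), some $p_0\unlhd x$ is at bounded distance from $z$.
Suppose that $p$ lies between $p_0$ and $x$.
Comparing this segment with the relative geodesic $(z,y)$, we see that $p$ is at bounded distance from $y$ or from $z$.
In the first case our term is $\lesssim E_{\rho'}(p,y)$. In the second case we replace $p_0$ with $p$.
So we may assume that $p\unlhd p_0$, and then
$$g(p,x)\lesssim g(p,p_0)g(z,y)=\CC(p,p_0)E_{\rho'}(p_0,z)\LL_{g_H}(z,y).$$
This proves~\eqref{hardyclaim}.

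Since $\LL_{g_H}\gamma=\LL_{g_H\gamma}$, we get $\mathcal N^2\lesssim B\|\gamma\|^2+B\mathcal N\|g_H\gamma\|_2$.
As $\mathcal N$ is finite, the lemma follows.
\end{proof}

\subsection{Paths with few visits to each coset}
From now on, a path $(x_0,\dots,x_n)$ has weight $(1+\eps)^{-n-1}\prod_iR\mu(x_{i-1}^{-1}x_i)$.
Thus $g(x,y)$ is the total weight of the paths from $x$ to $y$.
For an integer $M\ge1$, let $X_{Y,M}(x,y)$ be the weight of those with more than $M$ visits to the coset $Y$.
Let $L_M(x,y)$ be the weight of those with at most $M$ visits to every coset.
Splitting at the $(M+1)$th visit to $Y$, counted from either end, gives
\begin{equation}\label{defX}
X_{Y,M}(x,y)=\sum_{z\in Y}(Fq^M)(x,z)g(z,y)=\sum_{z\in Y}g(x,z)(q^MF^*)(z,y).
\end{equation}
On $Y\times Y$, this kernel equals $\beta_H:=q_H^Mg_H$.

\begin{proposition}\label{short}
Uniformly in $M$, we have $\|L_M\|\lesssim BM+B^2J$.
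\end{proposition}

\begin{proof}
Call a pair $(x,y)$ \emph{bad} if there is a coset $Y$ of some $H$ such that $d_Y(x,y)\ge D$ and $\beta_H(\pi_Yx,\pi_Yy)>\frac12g(\pi_Yx,\pi_Yy)$. Otherwise call it \emph{good}.

\emph{Bad pairs.}
Let $p=\pi_Yx$ and $p'=\pi_Yy$.
Count only the paths that visit $p$, later visit $p'$, and have more than $M$ visits to $Y$ from the first visit to $p$ to the last visit to $p'$. By~\eqref{ancona},
$$X_{Y,M}(x,y)\ge\frac{g(x,p)}{g(e)}\,\beta_H(p,p')\,\frac{g(p',y)}{g(e)}\ge c_0g(x,y)$$
for a uniform $c_0\in(0,1)$. So $L_M\le(1-c_0)g$ on bad pairs.

\emph{Good pairs.}
Let $\gamma_H=(1-(1-\frac1{2M})q_H)^{-1/2}$.
The binomial series shows that $\gamma_H\ge0$. Moreover
$$\|\gamma_H\|^2\le2M,\qquad\gamma_H^2(e)\ge1,\qquad g_H-\beta_H\le\sum_{m<M}q_H^m\le2\gamma_H^2\le4g_H.$$
We claim that, on good pairs,
\begin{equation}\label{good}
g\lesssim\sum_H\CC^*E_{5D}\gamma_H^2E_{5D}\CC.
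\end{equation}
This is clear on the diagonal.
Otherwise, let $x=x_0,\dots,x_n=y$ be a relative geodesic, and let $j\ge1$ be the least index such that $x_j$ is within $D$ of some $p'\unlhd y$.
By Lemma~\ref{geo}(1), $x_{j-1}$ is within $D$ of some $p\unlhd x$.
The Ancona inequalities give
$$g(x,y)\lesssim\CC(p,x)\,g(x_{j-1},x_j)\,\CC(p',y).$$
If $d(x_{j-1},x_j)\le3D$, the middle factor is bounded, while $(E_{5D}\gamma_H^2E_{5D})(p,p')\ge1$.
If not, $x_{j-1}$ and $x_j$ lie in a coset $Y$ of some $H$.
They are within $D$ of $\pi_Yx$ and $\pi_Yy$ respectively, so $d_Y(x,y)\ge D$.
As the pair is good,
$$g(x_{j-1},x_j)\lesssim g(\pi_Yx,\pi_Yy)\le4\gamma_H^2(\pi_Yx,\pi_Yy)\le4(E_{5D}\gamma_H^2E_{5D})(p,p').$$
This proves~\eqref{good}.

\emph{Conclusion.}
We have $\|g_H\gamma_H\|_2^2=\tau(\gamma_H^2g_H^2)\le2J$.
So Lemma~\ref{hardy} and the two steps above give a uniform $C$ such that
\begin{equation}\label{preboost}
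\|L_M\|\le\frac{1-c_0}{\eps}+C(BM+B^2J).
\end{equation}
Let $\eps'=c_0/\big(2C(BM+B^2J)\big)$. Enlarging $C$, we may assume that $\eps'\le\eps_0$.
If $\eps'\le\eps$, then $\|L_M\|\le\|g\|\le1/\eps'$ and we are done.

Otherwise, let $L'_M$ be the kernel $L_M$ at the parameter $\eps'$.
Since $B$ and $J$ are non-increasing, \eqref{preboost} at $\eps'$ gives $\eps'\|L_M'\|\le1-c_0/2$.
Now
$$(1+\eps)^{-n-1}=(1+\eps')^{-n-1}+(\eps'-\eps)\sum_{i=0}^n(1+\eps')^{-i-1}(1+\eps)^{-(n-i)-1},$$
and the constraint defining $L_M$ passes to subpaths.
Therefore $L_M\le L'_M+\eps'L'_ML_M$, and $\|L_M\|\le2/(c_0\eps')$.
\end{proof}

\subsection{Interaction between two cosets}
Let $H,H'\in\Omega_0$. For an invariant kernel $K$, let $K^\circ$ be obtained by deleting the entries $(x,y)$ with $xH=yH'$.
Thus $K^\circ=K-K_H$ if $H=H'$, and $K^\circ=K$ otherwise.

\begin{proposition}\label{two}
With $\vartheta=BJ/M$, we have $\|q_H^M\,g^\circ\,q_{H'}^M\|\lesssim(\vartheta+\vartheta^{1/2})/s$, uniformly in $M$.
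\end{proposition}

\begin{proof}
Write $\beta=\beta_H$ and $\beta'=\beta_{H'}$.
These kernels are symmetric and inherit the Harnack inequality from $g_H$ and $g_{H'}$.
Consider an entry $(x,y)$ with $Y=xH\ne Y'=yH'$, and choose $p\in\pi_Y(Y')$ and $p'\in\pi_{Y'}(Y)$.
By Lemma~\ref{geo}(5) and~\eqref{ancona}, $g(z,z')\lesssim g(z,p)g(p,p')g(p',z')$ for $z\in Y$ and $z'\in Y'$.
So our entry is
$$\lesssim\beta(x,p)\,g(p,p')\,\beta'(p',y).$$
We distinguish three cases, according to the position of $e$.

Suppose that $d_Y(e,p')\ge D$.
Then $[e,p']$ has an edge $(z_0,z)$ in $Y$, and $d(z,p)\le2D$.
The first vertex of $[e,p']$ in $Y'$ is $p'$ or its predecessor, so it is also the first vertex in $Y'$ of the segment from $z_0$ to $p'$.
Lemma~\ref{geo}(3,5) then shows that $d(\pi_{Y'}(e),p')\le3D$.
As $z\unlhd p'$, the entry is $\lesssim(\beta\,\CC E_{3D}\LL_{\beta'})(x,y)$.

If $d_{Y'}(e,p)\ge D$, the symmetric bound holds.

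In the remaining case, $p$ and $p'$ are within $2D$ of $\pi_Y(e)$ and $\pi_{Y'}(e)$ respectively. The entry is then $\lesssim(\LL_\beta^*\,g\,\LL_{\beta'})(x,y)$.

Altogether,
$$\|q_H^Mg^\circ q_{H'}^M\|\lesssim\|\beta\CC\|\|\beta'\|_2+\|\beta'\CC\|\|\beta\|_2+\|\beta\|_2\|\beta'\|_2/\eps.$$
By~\eqref{smoothing}, $\|\beta\|_2^2=\tau(Aq^{2M}g_H^3)\lesssim J/M$.
By Proposition~\ref{shift}, $\|\beta\|\lesssim1/s$ and $\|g_H\beta\|_2^2\lesssim J/s$.
Since $sBJ\lesssim1$, Lemma~\ref{hardy} gives $\|\beta\CC\|^2\lesssim B/s^2$.
The same bounds hold for $\beta'$, and we conclude using $\eps B\asymp s$.
\end{proof}

\subsection{Proof of Theorem~\ref{decoupling}}
Set $\kappa=\eta^{1/7}$ and $M=\lceil\kappa/s\rceil$.
Since $s\lesssim\eta\lesssim\kappa$, we have $M\asymp\kappa/s$. By Proposition~\ref{scales},
\begin{equation}\label{sizes}
BM+B^2J\lesssim\kappa/\eps,\qquad\vartheta+\vartheta^{1/2}\lesssim\kappa^3.
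\end{equation}

\emph{Step 1: almost orthogonality.}
The resolvent identity gives $g^2\le\frac2\eps g_{\eps/2}$, and the entries of $q$ increase when $\eps$ is halved.
Halving $\eps$ changes $s$, $B$ and $J$ by bounded factors, because $s$ is concave and $g\preceq g_{\eps/2}\preceq2g$.
So Proposition~\ref{two}, applied at $\eps/2$, gives $\|q_H^M(g^2)^\circ q_{H'}^M\|\lesssim\kappa^3/(s\eps)$.
Now
$$F_H^*F_{H'}=A_Hg^2A_{H'}=\delta_{HH'}W_H+A_H(g^2)^\circ A_{H'},$$
where $A_H=g_H^{-1}$. Using~\eqref{smoothing}, we obtain
\begin{equation}\label{gram}
\big\|q_H^{2M}\big(F_H^*F_{H'}-\delta_{HH'}W_H\big)q_{H'}^{2M}\big\|\lesssim\frac{\kappa^3}{M^2s\eps}\lesssim\kappa B.
\end{equation}
With Proposition~\ref{entrance}, this implies $\|F_Hq_H^{2M}\|^2\lesssim B$.

\emph{Step 2: approximating $g$.}
By~\eqref{defX} and the identity $g=g_HF_H^*$,
$$X:=\sum_YX_{Y,6M}=\sum_HF_Hq_H^{6M}g_HF_H^*.$$
A path with more than $6M$ visits to exactly $m$ cosets is counted $m$ times by $X$ and once by $g$.
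Since $|1-m|\le\one_{m=0}+\binom m2$, we have $|g-X|\le L_{6M}+X'$.
Here $X'$ counts each path once for every pair of cosets that it visits more than $6M$ times each.

Order such a pair as $(Y,Y')$, so that the $(3M+1)$th visit to $Y$ occurs no later than the $(3M+1)$th visit to $Y'$.
Split the path at the $(3M+1)$th visit to $Y$.
The second piece visits $Y'$ more than $3M$ times, so~\eqref{defX} gives
$$X'\le\sum_{H,H'}F_Hq_H^{3M}\,g^\circ\,q_{H'}^{3M}F_{H'}^*.$$
By Step~1 and Proposition~\ref{two}, $\|X'\|\lesssim B\kappa^3/s\lesssim\kappa/\eps$.
Proposition~\ref{short} and~\eqref{sizes} now give $\|g-X\|\lesssim\kappa/\eps$.

\emph{Step 3: comparing spectra.}
Write $X=ZZ^*$, where $Z$ is the row with entries $F_Hq_H^{3M}g_H^{1/2}$.
Let $Z_H=W_H^{1/2}q_H^{3M}g_H^{1/2}$.
By~\eqref{gram} and the bound $\|g_H\|\lesssim1/s$, the matrix $Z^*Z$ differs from the diagonal matrix with entries $Z_H^*Z_H$ by an operator of norm $\lesssim\kappa B/s\asymp\kappa/\eps$.
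Finally,
$$\big\|Z_HZ_H^*-W_H^{1/2}g_HW_H^{1/2}\big\|\le\|W_H\|\,\|g_H-q_H^{6M}g_H\|\lesssim BM\lesssim\kappa/\eps.$$
We have passed from $g$ to the operators $W_H^{1/2}g_HW_H^{1/2}$ by three perturbations of norm $\lesssim\kappa/\eps$ and two exchanges of an operator with its adjoint in a product.
The theorem follows from Lemma~\ref{index}. \qed

\section{From the spectral estimates to the local limit theorems}\label{secLLT}

\subsection{Proof of Theorem~\ref{mainspec}}
We have $N(\lambda)=n\big(1/(\lambda+\eps)\big)$, and Lemma~\ref{index} gives $n_{\rm par}(t)=\sum_H\ind(A_H-W_H/t)$.
So Theorem~\ref{decoupling} has the following consequence.
Given $K\ge1$ and $\delta\in(0,1]$, if $\eta(s(\eps))$ is small enough and $\eps\le\lambda\le K\eps$, then
\begin{equation}\label{pencil}
\sum_H\ind\big(A_H-(\lambda+\eps-\delta\eps)W_H\big)\le N(\lambda)\le\sum_H\ind\big(A_H-(\lambda+\eps+\delta\eps)W_H\big).
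\end{equation}

\emph{Item (1).}
We take $\delta=1$.
Since $\eps\|W\|\lesssim\eps B\asymp s$, we have $A-3\eps W\succeq\Delta_H-C's$ for some $C'$.
So~\eqref{pencil} gives $N(\eps)\le\nu(C's)$.

In the other direction, \eqref{psi} and Proposition~\ref{scales} show that $s(K\eps)\gtrsim\sqrt K\,s$ as long as $K\eps\le\eps_0$.
Fix $K$ such that $c_1s(K\eps)\ge(2C_1+2)s$ for small $\eps$.
By~\eqref{concave} and Proposition~\ref{shift},
$$A-K\eps W\preceq2A-A_{K\eps}\preceq2\Delta_H+2C_1s-c_1s(K\eps)\preceq2(\Delta_H-s).$$
So~\eqref{pencil} gives $N(K\eps)\ge\nu(s)$.

Given a small $\sigma$, apply the first bound with $s(\eps)=\sigma/C'$ and the second with $s(\eps)=\sigma$.
In both cases $\eps\asymp\psi(\sigma)$ and $\eta(s(\eps))\asymp\eta(\sigma)$. This proves item (1).

\emph{Item (2).}
Since $B=\int(\lambda+\eps)^{-2}dN(\lambda)$, we have $N(\psi(s))\le(\psi(s)+\eps)^2B\lesssim s\psi(s)$.
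Under the probability measure $B^{-1}(\lambda+\eps)^{-2}dN(\lambda)$, the variable $\eps/(\lambda+\eps)\le1$ has mean
$$\eta'=\eps\tau(g^3)/B\asymp\eps B^2J\asymp\eta(s).$$
So $[0,2\eps/\eta')$ has probability at least $\eta'/2$.
Hence $N(2\eps/\eta')\ge\eps^2B\eta'/2\asymp\eta(s)s\psi(s)$.

\emph{The convergent case.}
Here $\psi(s)\ge as$ with $a>0$, so by dominated convergence
$$\eta(s)\le a^{-1}\sum_m(ms\,\ee^{-ms})\,mu_m\underset{s\to0}{\longrightarrow}0.$$
Proposition~\ref{shift} shows that $q\to Q_H$ in norm.
By~\eqref{prefix}, each $F_v$ therefore tends to $F_{v,0}$ in norm.
Moreover $\|F_v\|\lesssim g_0(v)$, and $g_0$ is square summable since $\mu$ is convergent.
Hence $W=\sum_vF_v^*F_v$ converges in norm to $V_H$, which is thus bounded and satisfies $V_H\succeq1$.
It follows that, in norm,
$$A-(2\pm\delta)\eps W=\Delta_H-(1\pm\delta)\eps V_H+o(\eps).$$
Since $\tilde\nu(\lambda)=\sum_H\ind(\Delta_H-\lambda V_H)$, taking $\lambda=\eps$ in~\eqref{pencil} gives
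$$\tilde\nu((1-2\delta)\eps)\le N(\eps)\le\tilde\nu((1+2\delta)\eps)$$
for small $\eps$. \qed

\subsection{Proof of Theorem~\ref{main}}
Let $\mathsf p(t)=\int\ee^{-t\lambda}dN(\lambda)$ and $\mathsf u(t)=\int\ee^{-t\lambda}d\nu(\lambda)$.
By Lemma~\ref{discrete}, $R^np_n(e,e)\simeq\mathsf p(n)$ and $u_n\simeq\mathsf u(n)$.
For $\kappa>0$, put
$$\Phi_\kappa(t)=\mathsf u(\kappa/s_t)+s_t\psi(s_t)\,\ee^{-\kappa/\eta(s_t)}.$$
For small $\kappa$, the right side of Theorem~\ref{main} lies between constant multiples of $\Phi_{1/\kappa}(n)$ and $\Phi_\kappa(n)$, again by Lemma~\ref{discrete}.
The theorem therefore follows from the next two lemmas.

\begin{lemma}
There is $\kappa\in(0,1)$ such that $\Phi_{1/\kappa}(t)\lesssim\mathsf p(t)\lesssim\Phi_\kappa(t)$ for large $t$.
\end{lemma}

\begin{proof}
Write $s=s_t$ and $\eta=\eta(s)$, so that $\psi(s)=1/t$. Let $C\geq1$ be given by Theorem~\ref{mainspec}.
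Fix a small $\eta_1\le\min(\eta_0,1)$, and call an integer $j\ge1$ \emph{small} if $j\eta\le\eta_1$.
In that case $js\lesssim\eta_1$ and $\eta(js)\le\eta_0$, so Theorem~\ref{mainspec}(1) applies at $js$.
Moreover
$$\psi(js)\le js\big(\psi'(s)+js\psi''(s)\big)\le js\psi'(s)(1+j\eta)\le4j/t.$$

For the upper bound, recall that $j/t\le\psi(js)$.
So $N(j/(Ct))\le\nu(js)$ for small $j$.
For all $j$, we have $N(j/(Ct))\lesssim js\psi(js)\le j^3s\psi(s)$.
This follows from Theorem~\ref{mainspec}(2) when $js$ is close to $0$, and from $N\le1$ otherwise.
Hence
$$\mathsf p(t)\le\sum_{j\ge1}\ee^{-(j-1)/C}N\Big(\frac{j}{Ct}\Big)\lesssim\sum_{j\ge1}\ee^{-j/C}\nu(js)+s\psi(s)\sum_{j>\eta_1/\eta}j^3\ee^{-j/C}.$$
Since $\nu(js)\le\ee^{j/(2C)}\mathsf u(1/(2Cs))$, this is $\lesssim\Phi_\kappa(t)$ for small $\kappa$.

For the lower bound, Theorem~\ref{mainspec}(2) gives
\begin{equation}\label{lowertree}
\mathsf p(t)\gtrsim\eta\,s\psi(s)\,\ee^{-C/\eta}\ge s\psi(s)\,\ee^{-(C+1)/\eta}.
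\end{equation}
If $j$ is small, then $\nu(js)\le N(4Cj/t)\le\ee^{4Cj}\mathsf p(t)$.
If not, then $1/\eta<j/\eta_1$, and~\eqref{lowertree} gives
$$\nu(js)\lesssim j^3s\psi(s)\lesssim j^3\ee^{(C+1)j/\eta_1}\mathsf p(t).$$
So $\nu(js)\lesssim\ee^{C'j}\mathsf p(t)$ for all $j$ and some $C'$. We conclude that
$$\mathsf u\big((C'+1)/s\big)\le\sum_{j\ge1}\ee^{-(C'+1)(j-1)}\nu(js)\lesssim\mathsf p(t).\qedhere$$
\end{proof}

\begin{lemma}
For every $\kappa\in(0,1)$, the function $\Phi_\kappa$ is dominated by $\Phi_{1/\kappa}$.
\end{lemma}

\begin{proof}
Let $t'\ge Kt$ with $t$ and $K$ large, and write $s=s_t$ and $s'=s_{t'}$.
By~\eqref{psi}, $s'\le s/\sqrt K$. So $\mathsf u(\kappa/s')\le\mathsf u(1/(\kappa s))$ if $K\ge\kappa^{-4}$.
It remains to bound $\Theta=s'\psi(s')\ee^{-\kappa/\eta(s')}$.
Splitting the integral~\eqref{psisecond} at $\lambda=s$, we find $C_2$, independent of $K$, such that
$$\psi''(s')\le C_2\max\big(\nu(s)/s'^3,\ \psi''(s)\big).$$

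If the first term is the larger one, then
$$\kappa\Theta\le s'\psi(s')\eta(s')=s'^3\psi''(s')\le C_2\nu(s)\le C_2\ee^{1/\kappa}\,\mathsf u(1/(\kappa s)).$$

Assume now that $\psi''(s')\le C_2\psi''(s)$.
If $\eta(s)\ge1/(2C_2)$, the bound $\Theta\le s\psi(s)$ is enough.
Otherwise
$$\psi'(s)-\psi'(s')\le C_2s\psi''(s)\le C_2\eta(s)\psi'(s)\le\psi'(s)/2,$$
so that $\psi(s')/s'\ge\psi(s)/(4s)$.
Then $\eta(s')\le4C_2(s'/s)\eta(s)\le\kappa^2\eta(s)$ for large $K$, and $\Theta\le s\psi(s)\ee^{-1/(\kappa\eta(s))}$.
\end{proof}

\subsection{Proof of Theorem~\ref{mainconv}}
We saw that $V_H$ is bounded and that $V_H\succeq1$.
Since $\tau$ is a trace, $U(t)=\int\ee^{-t\lambda}d\tilde\nu(\lambda)$.
Also $R^np_n(e,e)=\int(1-\lambda)^ndN(\lambda)$, and the spectrum of $\Delta$ is contained in $[0,2)$ by Lemma~\ref{discrete}.
So any region $\lambda\ge\lambda_0>0$ contributes an exponentially small amount to these integrals.
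Near $0$, we use $1-\lambda=\ee^{-\lambda(1+o(1))}$, integrate by parts, and apply the last part of Theorem~\ref{mainspec}.
For each $\delta\in(0,1/2)$, this gives $c>0$ such that
$$U((1+\delta)n)-O(\ee^{-cn})\le R^np_n(e,e)\le U((1-\delta)n)+O(\ee^{-cn}).$$

Now $N(\lambda)>0$ for all $\lambda>0$, and $N(0^+)=0$ because $G(e,e|R)<\infty$.
Thus $d\tilde\nu$ charges every interval $(0,\lambda)$.
So $U$ is strictly decreasing, and $U(bn)-U(b'n)$ decays subexponentially when $0<b<b'$.
The error terms can therefore be dropped after doubling $\delta$.
Since $U$ is continuous, we obtain the sequence $t_n$.

By Lemma~\ref{index}, $\nu(\lambda)\le\tilde\nu(\lambda)\le\nu(C\lambda)$ with $C=\max_H\|V_H\|$.
Hence $R^np_n(e,e)\simeq U(n)\simeq u_n$.
If $u_{2n}\asymp u_n$, then $U(n)\asymp u_n$, and $U(t/2)\le C'U(t)$ for some $C'$.
As $U$ is log-convex, $U((1-\delta)t)\le C'^{2\delta}U(t)$. Thus $U(t_n)\sim U(n)$. \qed

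\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{corpower}]
In the three cases, $\psi''(s)$ is comparable to $1$, $\log(1/s)$ and $s^{\alpha-3}$ respectively.
Since $a=0$, we get $\psi(s)\asymp s^2\psi''(s)$, so $\eta\asymp1$.
By Lemma~\ref{discrete} and~\eqref{psisecond}, $u_{\lceil1/s\rceil}\lesssim s^3\psi''(s)\lesssim s\psi(s)$.
So Theorem~\ref{main} gives $R^np_n(e,e)\simeq s_n/n$.
Finally, $s_n$ is comparable to $n^{-1/2}$, $(n\log n)^{-1/2}$ and $n^{-1/(\alpha-1)}$ respectively.
\end{proof}

For Corollary~\ref{coramenable}, we compare Dirichlet forms, following C.~Pittet and L.~Saloff-Coste \cite{PSC}.

\begin{lemma}\label{amenable}
If $H\in\mathcal D$ is amenable, then $Q_H^n(e,e)\simeq\phi_H(n)$.
\end{lemma}

\begin{proof}
Let $P_H$ be the Markov operator of a lazy simple random walk on $H$, which is finitely generated \cite[Proposition~2.29]{Osin}.
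By Lemmas~\ref{index} and~\ref{discrete}, it suffices to show that the quadratic forms of $\Delta_H$ and $1-P_H$ are comparable.

On an amenable group, the norm of a non-negative invariant kernel is its row sum.
So $Q_H$ is an irreducible symmetric Markov kernel.
Writing each generator as a product of elements of its support gives $1-P_H\preceq C\Delta_H$.

For the converse, let $\varphi(x)=\sum_{h\in H}F(x,h)$.
Then $\varphi=1$ on $H$, and $\varphi(hv)=\|F_v\|\lesssim g(v)$ by Proposition~\ref{entrance}.
Also $(\Delta+\eps)\varphi=b\one_H$, where $b=(1+\eps)(1-\|q\|)$ is the bottom of the spectrum of $A$.
Since $H\in\mathcal D$, Proposition~\ref{shift} gives $b\le C_1s$.

Extend a finitely supported function $\xi$ on $H$ to a function $\zeta$ on $\Gamma$ by
$$\zeta(y)=\frac{\sum_{h\in H}\chi(h^{-1}y)\xi(h)}{\sum_{h\in H}\chi(h^{-1}y)}\qquad(y\notin H).$$
The denominator is at least $1$, and only the $h$ within $D_1$ of $\pi_H(y)$ contribute.
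By Lemma~\ref{cutoff}, there is $D_2$ such that neighbours $y=hv$ and $y'$ satisfy
$$|\zeta(y)-\zeta(y')|\lesssim\theta^{\hat d(e,v)}\max_{h'\in H,\ d(h,h')\le D_2}|\xi(h)-\xi(h')|.$$
This includes the case where $y$ or $y'$ lies in $H$, because $\hat d(e,v)$ is then bounded.
The function $\varphi\zeta$ lies in $\ell^2(\Gamma)$ and extends $\xi$. So~\eqref{variational} gives
$$\langle\Delta_H\xi,\xi\rangle\le\langle(\Delta+\eps)\varphi\zeta,\varphi\zeta\rangle=b\|\xi\|^2+\frac R2\sum_{y,y'}\mu(y^{-1}y')\varphi(y)\varphi(y')\big(\zeta(y)-\zeta(y')\big)^2.$$
Here $\varphi(y)\varphi(y')\lesssim g(v)^2$, and $\sum_v\theta^{2\hat d(e,v)}g_0(v)^2$ is finite.
So the last sum is $\lesssim\langle(1-P_H)\xi,\xi\rangle$, uniformly in $\eps$. We conclude by letting $\eps$ tend to $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coramenable}]
The groups outside $\mathcal D$ contribute exponentially small terms to $u_n$.
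If $\mu$ is convergent, then $u_n\simeq R^np_n(e,e)$ decays subexponentially, so $\mathcal D\neq\emptyset$.
Item (1) follows from Theorem~\ref{mainconv} and Lemma~\ref{amenable}.

For item (2), we use the theorems of Varopoulos and Gromov; see \cite{Woess}.
They give $\phi_H(n)\asymp n^{-d/2}$ if $H$ has polynomial growth of degree $d$, and superpolynomial decay of $\phi_H$ if $H$ does not have polynomial growth.
Since $\sum mu_m<\infty$, we have $d\ge5$.
If $d\in\{5,6\}$, then $u_m\asymp m^{-d/2}$. Otherwise $u_m\lesssim m^{-7/2}$.
It remains to apply Corollary~\ref{corpower}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alexopoulos} G.~Alexopoulos, \emph{A lower estimate for central probabilities on polycyclic groups}, Canad. J. Math. 44 (1992).
\bibitem{CG} E.~Candellero and L.~Gilch, \emph{Phase transitions for random walk asymptotics on free products of groups}, Random Structures Algorithms 40 (2012).
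\bibitem{Cartwright} D.~Cartwright, \emph{Some examples of random walks on free products of discrete groups}, Ann. Mat. Pura Appl. 151 (1988).
\bibitem{DS} C.~Dru\c tu and M.~Sapir, \emph{Relatively hyperbolic groups with rapid decay property}, Int. Math. Res. Not. (2005).
\bibitem{D1} M.~Dussaule, \emph{Local limit theorems in relatively hyperbolic groups I: rough estimates}, Ergodic Theory Dynam. Systems 42 (2022); arXiv:2004.12777.
\bibitem{D2} M.~Dussaule, \emph{Local limit theorems in relatively hyperbolic groups II: the non-spectrally degenerate case}, Compos. Math. 158 (2022).
\bibitem{DG} M.~Dussaule and I.~Gekhtman, \emph{Stability phenomena for Martin boundaries of relatively hyperbolic groups}, Probab. Theory Related Fields 179 (2021).
\bibitem{DPT1} M.~Dussaule, M.~Peign\'e and S.~Tapie, \emph{A local limit theorem for convergent random walks on relatively hyperbolic groups}, arXiv:2202.11339.
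\bibitem{DPT2} M.~Dussaule, M.~Peign\'e and S.~Tapie, \emph{Exotic local limit theorems at the phase transition in free products}, arXiv:2303.05818.
\bibitem{GH} \'E.~Ghys and P.~de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.
\bibitem{Gouezel} S.~Gou\"ezel, \emph{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. 27 (2014).
\bibitem{Haagerup} U.~Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979).
\bibitem{Luck} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
\bibitem{Osin} D.~Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).
\bibitem{PSC} C.~Pittet and L.~Saloff-Coste, \emph{On the stability of the behavior of random walks on groups}, J. Geom. Anal. 10 (2000).
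\bibitem{Sisto} A.~Sisto, \emph{Projections and relative hyperbolicity}, Enseign. Math. 59 (2013); arXiv:1010.4552.
\bibitem{Woess} W.~Woess, \emph{Random walks on infinite graphs and groups}, Cambridge University Press, 2000.
\end{thebibliography}

\end{document}
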